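\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\Id}{Id}
\setlist[enumerate]{leftmargin = 2em}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Stable Yang--Mills connections on $\CC\PP^n$]{Stable Yang--Mills connections on $\CC\PP^{n}$ that are not holomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

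\begin{document}

\maketitle

\begin{abstract}
We show that the Lawson--Simons theorem on $\CC\PP^n$, by which stable objects are complex, fails for the Yang--Mills functional. For every $n\geq 3$ we exhibit an irreducible $SO(2n+1)$ Yang--Mills connection on $\CC\PP^n$, with the Fubini--Study metric, which is a strict local minimizer modulo gauge and whose curvature is nowhere of type $(1,1)$. In fact the curvature is injective on bivectors, so the connection satisfies no instanton equation. The example persists under perturbations of the metric. It also gives stable, non-holomorphic critical points of the Yang--Mills--Higgs functional in higher rank with nowhere vanishing Higgs field.
\end{abstract}

\section{Introduction}
\subsection{Motivation and main results}
Lawson--Simons~\cite{LS} proved two theorems about stable currents. On the round sphere there are none, and on $\CC\PP^n$ they are integral combinations of complex subvarieties. Both have served as models for other variational problems. The second one predicts that on $\CC\PP^n$ stability should force a solution of second-order equations to solve the first-order equations attached to the complex structure.

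The prediction has a good record. Ohnita~\cite{Ohn} showed that stable harmonic maps from $\CC\PP^n$ are pluriharmonic. Cheng~\cite{Che1}, whose paper is our starting point, showed that stable solutions of the Ginzburg--Landau equation on $\CC\PP^n$ are constant. He also ruled out non-trivial stable abelian Yang--Mills--Higgs fields on $S^n$ for $n\geq4$, and Jin~\cite{Jin} recently settled the case $n=3$. Stable abelian Yang--Mills--Higgs fields with non-zero section solve the vortex equations on $\CC\PP^1$, by Cheng~\cite{Che2}, and on $\RR^4$ under quadratic energy growth, by Badran~\cite{Bad}.

In gauge theory this line of work began with the Yang--Mills functional
\begin{equation}\label{eq:YM}
\YM(D)=\frac12\int_M|F_D|^2\,d\mu_g,
\end{equation}
where $D$ is a connection with compact structure group and $F_D$ is its curvature. Here the theorem on spheres has a complete analogue in high dimensions: stable Yang--Mills connections on $S^n$ are flat for $n\geq5$ (Simons, see~\cite{BL}). Kobayashi--Ohnita--Takeuchi~\cite{KOT} extended this to other spaces. On compact oriented homogeneous four-manifolds, such as $\CC\PP^2$, Bourguignon--Lawson~\cite{BL} proved that stable $SU(2)$ connections are self-dual, anti-self-dual or abelian. Stern~\cite{Ste} showed for general structure groups that the adjoint bundle splits into self-dual and anti-self-dual pieces.

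On $\CC\PP^n$ with $n\geq3$, the natural counterparts of complex subvarieties are the connections whose curvature has type $(1,1)$. These define holomorphic bundles, and they include the Hermitian--Yang--Mills connections~\cite{UY}, which minimize energy. The analogue of the second theorem of Lawson--Simons would thus say that every stable Yang--Mills connection on $\CC\PP^n$ has curvature of type $(1,1)$. As far as we know, this has been neither proved nor disproved. The purpose of this paper is to show that it is false for every $n\geq3$.

Throughout, $\CC\PP^n$ carries the Fubini--Study metric $g$ of holomorphic sectional curvature $4$, with Levi-Civita connection $\nabla$. We call a Yang--Mills connection \emph{strictly stable} if the second variation is non-negative and vanishes only on infinitesimal gauge transformations.

\begin{thm}\label{thm:main}
Let $n\geq3$ and $t=\sqrt{(2n+2)/(2n-1)}$. On the Euclidean vector bundle $E=T\CC\PP^n\oplus\RR e_0$, define a metric connection by
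\begin{equation}\label{eq:D}
D_XY=\nabla_XY-t\langle X,Y\rangle e_0,\qquad D_Xe_0=tX.
\end{equation}
Then the following hold.
\begin{enumerate}
\item[(a)] $D$ is a Yang--Mills connection with holonomy group $SO(2n+1)$.
\item[(b)] At every point the curvature $F_D:\Lambda^2T\CC\PP^n\to\fso(E)$ is injective. In particular, $F_D^{0,2}$ vanishes nowhere.
\item[(c)] $D$ is strictly stable. Moreover, for $p>2n$, every metric connection on $E$ which is sufficiently $W^{1,p}$-close to $D$, and not gauge equivalent to it, has strictly larger energy.
\end{enumerate}
\end{thm}

The phenomenon does not depend on the symmetry of the metric.

\begin{thm}\label{thm:nearby}
Let $n\geq3$. For every smooth Riemannian metric on $\CC\PP^n$ sufficiently close to $g$ in $C^3$, the bundle $E$ carries a smooth, strictly stable Yang--Mills connection with holonomy $SO(2n+1)$ and everywhere injective curvature.
\end{thm}

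Next we turn to the Yang--Mills--Higgs functional of~\cite{Che1}. For a section $u$ of a Euclidean vector bundle and a metric connection $D$, it is given by
\begin{equation}\label{eq:YMH}
F_\ep(u,D)=\int_M\ep^2|F_D|^2+|Du|^2+\frac{(1-|u|^2)^2}{4\ep^2}\,d\mu_g.
\end{equation}
The abelian theory is the case of an oriented bundle of rank two. In any rank, stable critical points on $S^n$ are flat for $n\geq5$, by Han--Jin--Wen~\cite{HJW}. On $\CC\PP^n$ we have the following.

\begin{thm}\label{thm:Higgs}
Let $n\geq3$. For all sufficiently small $\ep>0$, the functional $F_\ep$ has a stable critical point on the rank $2n+2$ bundle $E\oplus\RR$ over $\CC\PP^n$, with $|u|\equiv1$ and with everywhere injective curvature.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item[(1)] Part (b) of Theorem~\ref{thm:main} says that the components of $F_D$ span all $2$-forms. The usual first-order reductions of the Yang--Mills equation confine these components to a proper subspace. This is so for the Hermitian--Yang--Mills equation with respect to any almost complex structure, and for the $\Omega$-anti-self-duality equations of~\cite{Tia}. Hence $D$ satisfies none of them, even locally.
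\item[(2)] The restriction $n\geq3$ is sharp. For $n=2$, formula~\eqref{eq:D} defines a self-dual connection, in agreement with~\cite{BL,Ste}.
\item[(3)] As in~\cite{BL}, stability refers to variations with the given structure group. We do not claim that $D$ remains stable when the group is enlarged to $U(2n+1)$, and a computation which we omit indicates that it does not. We leave open whether there are examples with unitary structure group.
\end{enumerate}
\end{rmk}

The connection~\eqref{eq:D} is not new. Up to normalization it is the conformal Cartan connection, or tractor connection, of an Einstein metric, and it is known to solve the Yang--Mills equation (see Gover--Somberg--Sou\v{c}ek~\cite{GSS}). What is new is its stability. The closest earlier result is that of Laquer~\cite{Laq}, who used Casimir operators to compute the index of the canonical connection of a symmetric space, and we borrow this idea. The canonical connection of $\CC\PP^n$ has curvature of type $(1,1)$, however, and its Jacobi operator is a difference of Casimir operators. The Jacobi operator of $D$ has an additional first-order coupling, and the main task is to control it.

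We now outline the proof. A variation of $D$ is a pair of tensors $(A,h)$ on the base. On any Einstein manifold, we express the gauge-fixed second variation through the Lichnerowicz Laplacian $\Delta$, some algebraic terms, and one term coupling $A$ to the derivative of $h$. On $\CC\PP^n$ the eigenvalues of $\Delta$ are $0$, $4n+4$, and numbers at least $8n$. The kernel is easy to handle, and on the high eigenspaces the Cauchy--Schwarz inequality controls the coupling. The remaining eigenspace is the one generated by first eigenfunctions, which supplies the test variations in~\cite{LS,Che1}. There we write the second variation as a sum of squares, one of them with coefficient $2n-5$.

The paper is organized as follows. Section 1.2 fixes notation. In Section 2 we derive the second variation formula on an Einstein manifold. In Section 3 we specialize to $\CC\PP^n$ and prove Theorem~\ref{thm:main}. Theorems~\ref{thm:nearby} and~\ref{thm:Higgs} are proved in Section 4.

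\subsection{Notation and terminology}
Let $(M,g)$ be a closed Riemannian manifold of dimension $N$, and let $e_1,\dots,e_N$ be a local orthonormal frame. Repeated indices are summed from $1$ to $N$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for pointwise inner products and norms, and $(\cdot,\cdot)$ and $\|\cdot\|$ for their $L^2$ versions. Differential forms are normed by summing over increasing indices.

For a Euclidean space $V$ we identify $\Lambda^2V$ with $\fso(V)$ by
\[
(X\wedge Y)Z=\langle Y,Z\rangle X-\langle X,Z\rangle Y,
\]
and we use the inner product $\langle B,C\rangle=\frac12\tr(B^{T}C)$. Thus
\begin{equation}\label{eq:wedge}
\langle B,X\wedge Y\rangle=\langle BY,X\rangle\quad\text{for }B\in\fso(V).
\end{equation}
Our curvature convention is $F_{X,Y}=[D_X,D_Y]-D_{[X,Y]}$, and we abbreviate $F_{ij}=F_{e_i,e_j}$. The curvature operator $\cR$ of $M$ is the symmetric endomorphism of $\Lambda^2TM$ with $R_{X,Y}=\cR(X\wedge Y)$.

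The Lichnerowicz Laplacian on tensors is
\[
\Delta=\nabla^*\nabla+q,\qquad q=-\sum_{i<j}(e_i\wedge e_j)_*\,(R_{ij})_*,
\]
where $B_*$ denotes the action of $B\in\fso(TM)$ as a derivation. Note that $\Delta$ is non-negative on functions. If $\cR\geq0$ then $q\geq0$, as one sees by diagonalizing $\cR$. Suppose that $\Ric=\rho g$. Then $q=\rho$ on vectors and $q=2\rho-2\cR$ on $\Lambda^2TM$. For a $1$-form $b$ with values in a tensor bundle, and $b_i=b(e_i)$, we have
\begin{equation}\label{eq:q}
\langle qb,b\rangle=\rho|b|^2+\langle qb_i,b_i\rangle+2\langle (R_{ij})_*b_i,b_j\rangle.
\end{equation}

On $\CC\PP^n$ we have $N=2n$ and $\rho=2n+2$. With $J$ denoting the complex structure,
\begin{equation}\label{eq:FS}
\cR(X\wedge Y)=X\wedge Y+JX\wedge JY+2\langle X,JY\rangle J.
\end{equation}
The eigenvalues of $\cR$ are $0$, on the skew endomorphisms anticommuting with $J$; $2$, on those commuting with $J$ and orthogonal to it; and $\rho$, on $J$ itself. The first non-zero eigenvalue of $\Delta$ on functions is $2\rho$. If $f$ is a corresponding eigenfunction, then $J\nabla f$ is a Killing field, and so the Hessian $\nabla^2f$ commutes with $J$.

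\section{First and second variations of the Yang--Mills functional}
\subsection{Preliminaries}
In this section $(M^N,g)$ is a closed Einstein manifold with $\Ric=\rho g$ and $\rho>0$. For a $1$-form $b$ with values in a Euclidean bundle with metric connection $D$ and curvature $F$, the Weitzenb\"ock formula (see~\cite[Section 3]{BL}) gives
\begin{equation}\label{eq:weitz}
\|d_Db\|^2+\|d_D^*b\|^2=\|Db\|^2+\rho\|b\|^2+\int_M\langle F_{ij}b_i,b_j\rangle\,d\mu_g.
\end{equation}

A metric connection $D$ on a bundle $E$ is Yang--Mills if $d_D^*F=0$. Its second variation along $a\in\Omega^1(\fso(E))$ is then
\begin{equation}\label{eq:Q}
Q(a)=\frac{d^2}{ds^2}\Big|_{s=0}\YM(D+sa)=\|d_Da\|^2+\int_M\langle F_{ij},[a_i,a_j]\rangle\,d\mu_g.
\end{equation}
We also use the gauge-fixed form $\cQ(a)=Q(a)+\|d_D^*a\|^2$. By~\eqref{eq:weitz},
\begin{equation}\label{eq:cQ}
\cQ(a)=\|Da\|^2+\rho\|a\|^2+2\int_M\langle F_{ij},[a_i,a_j]\rangle\,d\mu_g.
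\end{equation}

\begin{lemm}\label{lemm:gauge}
Suppose that $D$ is Yang--Mills and that $\cQ(a)>0$ for all smooth $a\neq0$. Then there is $\kappa>0$ such that $\cQ(a)\geq\kappa\|a\|_{W^{1,2}}^2$. Moreover, $D$ is strictly stable and is a strict local minimizer modulo gauge in the $W^{1,p}$ topology, for $p>N$.
\end{lemm}
\begin{proof}
By~\eqref{eq:cQ}, $\cQ$ is the quadratic form of a self-adjoint operator $D^*D+(\text{order zero})$. Its eigensections are smooth, so its lowest eigenvalue is positive, and the first assertion follows.

Write $a=a'+d_D\varphi$ with $d_D^*a'=0$. By gauge invariance, $d_D\varphi$ lies in the null space of $Q$. Hence $Q(a)=Q(a')=\cQ(a')$, which gives strict stability.

Finally, by the local slice theorem~\cite[Chapter 8]{Weh}, a connection $W^{1,p}$-close to $D$ is gauge equivalent to $D+a$, where $d_D^*a=0$ and $a$ is small in $W^{1,p}\subset L^\infty$. Expanding the energy gives
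\[
\YM(D+a)-\YM(D)\geq\tfrac12\cQ(a)-C\|a\|_{L^\infty}\|a\|^2_{W^{1,2}},
\]
which is positive unless $a=0$.
\end{proof}

\subsection{The Cartan connection of an Einstein manifold}
Let
\[
c=\frac{\rho}{N-1},\qquad t=\sqrt c,\qquad E=TM\oplus\RR e_0,\qquad D_X=\nabla_X+t\,X\wedge e_0,
\]
where $\nabla e_0=0$. On $\CC\PP^n$ this is the connection~\eqref{eq:D}. For $B\in\fso(TM)$ and $X,Y\in TM$ we have
\begin{equation}\label{eq:brackets}
[B,X\wedge e_0]=BX\wedge e_0,\qquad[X\wedge e_0,Y\wedge e_0]=-X\wedge Y.
\end{equation}

\begin{lemm}\label{lemm:YM}
The connection $D$ is Yang--Mills, and $F_{X,Y}=(\cR-c)(X\wedge Y)$.
\end{lemm}
\begin{proof}
The formula for $F$ follows from~\eqref{eq:brackets}, since $\nabla$ is torsion-free. Using~\eqref{eq:brackets} again,
\begin{equation}\label{eq:DF}
(D_ZF)_{X,Y}=(\nabla_ZR)_{X,Y}-t\,(F_{X,Y}Z)\wedge e_0.
\end{equation}
Put $Z=X=e_k$ and sum over $k$. The first term vanishes by the second Bianchi identity, because $\Ric$ is parallel. The second vanishes because $F_{e_k,Y}e_k=(-\rho+c(N-1))Y=0$.
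\end{proof}

\subsection{The second variation formula}
We write a variation $a\in\Omega^1(\fso(E))$ as
\[
a_i=A_i+h_i\wedge e_0,\qquad h_i=he_i,
\]
where $A\in\Omega^1(\fso(TM))$ and $h$ is an endomorphism of $TM$. Then $|a|^2=|A|^2+|h|^2$, with $|h|^2=\langle h_i,h_i\rangle$. We define a vector field $\tau A$, a $3$-form $\sigma A$, and a form $Ph\in\Omega^1(\fso(TM))$ by
\begin{gather*}
\tau A=A_ie_i,\qquad (Ph)_i=e_k\wedge(\nabla_kh)e_i,\\
\sigma A(U,V,W)=\langle A_UV,W\rangle+\langle A_VW,U\rangle+\langle A_WU,V\rangle.
\end{gather*}
We let $\cR$ act on the values of $A$, so that $(\cR A)_i=\cR(A_i)$.

\begin{prop}\label{prop:2nd-var}
For the connection $D$ we have
\begin{align}\label{eq:2nd-var}
\cQ(A,h)={}&\big((\Delta-2\rho)A,A\big)+2(\cR A,A)+2c\|\tau A\|^2+2c\|\sigma A\|^2+4t\,(A,Ph)\\
\nonumber&+(\Delta h,h)+2c\int_M(\tr h)^2-\tr(h^2)\,d\mu_g.
\end{align}
\end{prop}
\begin{proof}
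We evaluate~\eqref{eq:cQ}, computing in a frame which is parallel at the point in question. By~\eqref{eq:brackets},
\[
D_ka_i=\big(\nabla_kA_i-t\,e_k\wedge h_i\big)+\big(\nabla_kh_i-tA_ie_k\big)\wedge e_0.
\]
Summing over $i$ and $k$, we have $|e_k\wedge h_i|^2=(N-1)|h|^2$ and $|A_ie_k|^2=2|A|^2$. There are two cross terms. By~\eqref{eq:wedge}, $-\langle\nabla_kh_i,A_ie_k\rangle=\langle A,Ph\rangle$. After an integration by parts, $-\langle\nabla_kA_i,e_k\wedge h_i\rangle$ has the same integral. Hence
\begin{equation}\label{eq:Da}
\|Da\|^2=\|\nabla A\|^2+2c\|A\|^2+\|\nabla h\|^2+\rho\|h\|^2+4t\,(A,Ph).
\end{equation}
Next, since $F$ takes values in $\fso(TM)$,
\[
\langle F_{ij},[a_i,a_j]\rangle=\big\langle R_{ij}-c\,e_i\wedge e_j,\ [A_i,A_j]-h_i\wedge h_j\big\rangle.
\]
The terms containing $R_{ij}$ are given by~\eqref{eq:q}:
\begin{align*}
2\langle R_{ij},[A_i,A_j]\rangle&=\langle qA,A\rangle-3\rho|A|^2+2\langle\cR A,A\rangle,\\
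-2\langle R_{ij},h_i\wedge h_j\rangle&=\langle qh,h\rangle-2\rho|h|^2.
\end{align*}
For the other terms, first note that $\langle e_i\wedge e_j,h_i\wedge h_j\rangle=(\tr h)^2-\tr(h^2)$. Also, with $A_{ijk}=\langle A_ie_j,e_k\rangle$, we have $|A|^2=\frac12A_{ijk}A_{ijk}$ and $|\sigma A|^2=|A|^2+A_{ijk}A_{jki}$. Therefore
\[
\langle e_i\wedge e_j,[A_i,A_j]\rangle=-|\tau A|^2+\langle A_ie_j,A_je_i\rangle=|A|^2-|\tau A|^2-|\sigma A|^2.
\]
Substituting these identities and~\eqref{eq:Da} into~\eqref{eq:cQ} gives~\eqref{eq:2nd-var}.
\end{proof}

We will need the following facts about $P$.

\begin{lemm}\label{lemm:P}
\begin{enumerate}
\item[(a)] If $\cR\geq0$, then $\|Ph\|^2\leq(\Delta h,h)$.
\item[(b)] If $f$ is a smooth function and $X=\nabla f$, then
\[
P(f\Id)_i=X\wedge e_i,\qquad P(\nabla^2f)_i=\cR(e_i\wedge X).
\]
\end{enumerate}
\end{lemm}
\begin{proof}
Regard the transpose $h^T$ as a $TM$-valued $1$-form. Then $|Ph|=|d_\nabla h^T|$. By~\eqref{eq:weitz} and~\eqref{eq:q},
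\[
\|Ph\|^2\leq\|\nabla h\|^2+\tfrac12(qh,h),
\]
where we used that $q$ commutes with transposition. Since $q\geq0$, this proves (a).

The first formula in (b) is immediate. For the second, let $B=\nabla^2f$. As $B$ is symmetric,
\[
\langle(PB)_i,e_j\wedge e_k\rangle=\langle(\nabla_jB)e_k-(\nabla_kB)e_j,e_i\rangle=\langle R_{jk}X,e_i\rangle=\langle\cR(e_i\wedge X),e_j\wedge e_k\rangle.\qedhere
\]
\end{proof}

\section{Stability of the Cartan connection on $\CC\PP^n$}
From now on $M=\CC\PP^n$ with $n\geq3$. Then
\begin{equation}\label{eq:c}
c=\frac{2n+2}{2n-1}\in\Big(1,\frac85\Big].
\end{equation}

\subsection{The Lichnerowicz Laplacian on $\CC\PP^n$}
Write $\CC\PP^n=G/K$, with $G=PU(n+1)$ and $K=U(n)$ acting on the tangent space in the standard way. We use the standard fact that, on a compact symmetric space, $\Delta$ acts on tensor fields as the Casimir operator of $G$ (see~\cite{Koi,SW}).

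The irreducible representations of $G$ are indexed by integer vectors $m_1\geq\dots\geq m_{n+1}$ with sum zero. Let $s_j=m_1+\dots+m_j$. The Casimir eigenvalue is then
\begin{equation}\label{eq:Casimir}
\lambda(m)=2\sum_{i=1}^{n+1}m_i^2+4\sum_{j=1}^ns_j.
\end{equation}
The normalization is fixed by the adjoint representation $(1,0,\dots,0,-1)$, which is realized on the first eigenfunctions and has $\lambda=4n+4=2\rho$.

\begin{lemm}\label{lemm:spectrum}
On any tensor bundle over $\CC\PP^n$, each eigenvalue of $\Delta$ is $0$, is $2\rho$, or is at least $8n$. The kernel consists of the $G$-invariant tensors, and the $2\rho$-eigenspace is a sum of copies of the adjoint representation.
\end{lemm}
\begin{proof}
Suppose that $m$ is neither zero nor the adjoint weight. Then its positive entries have sum at least $2$, and its negative entries have sum at most $-2$. Hence $\sum m_i^2\geq4$, and clearly $s_1,s_n\geq1$. Let $2\leq j\leq n-1$. If $m_{j+1}<0$, then $s_j\geq n+1-j\geq2$. If $m_{j+1}\geq0$, then $s_j\geq m_1+m_2$, and this is at least $2$, since otherwise the only positive entry would be $m_1=1$. Thus $\lambda(m)\geq8+4(2n-2)=8n$.
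\end{proof}

\begin{lemm}\label{lemm:first}
Suppose that $\Delta A=2\rho A$ and $\Delta h=2\rho h$.
\begin{enumerate}
\item[(a)] There are functions $f_1,\dots,f_4$ with $\Delta f_k=2\rho f_k$ such that
\begin{equation}\label{eq:h}
h=(f_1\Id+\nabla^2f_2)+(f_3\Id+\nabla^2f_4)J.
\end{equation}
The first summand is symmetric and the second is skew.
\item[(b)] If $\cR A=0$ and $\sigma A=0$, then $A=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
As a representation of $K$, the complexified adjoint representation of $G$ is
\begin{equation}\label{eq:branching}
\CC\oplus\mathfrak{sl}_n(\CC)\oplus T^{1,0}\oplus T^{0,1}.
\end{equation}
The central circle of $K$ acts on the four summands with weights $0,0,1,-1$. The complexified endomorphisms of the tangent space consist of two copies of $\CC\oplus\mathfrak{sl}_n(\CC)$, together with summands of weight $\pm2$. By Frobenius reciprocity, the adjoint representation occurs exactly four times among endomorphism fields. The four equivariant maps in~\eqref{eq:h} are linearly independent, since the Hessian of a non-zero first eigenfunction is not a multiple of the identity when $n\geq2$. This proves (a).

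For (b), evaluation at a point is equivariant under the isotropy group of that point. By~\eqref{eq:branching}, the values of $A$ have no component of weight $\pm3$. In other words, the complex trilinear form $\langle A_UV,W\rangle$ vanishes when $U,V,W$ all have the same type. If $\cR A=0$, then each $A_U$ anticommutes with $J$, so the form also vanishes when $V$ and $W$ have opposite types. In the remaining case $V$ and $W$ have the same type and $U$ has the opposite one. Then the last two terms in $\sigma A(U,V,W)$ vanish, and $\langle A_UV,W\rangle=\sigma A(U,V,W)=0$.
\end{proof}

All the operators in~\eqref{eq:2nd-var} are $G$-equivariant, so they commute with $\Delta$. Hence the eigenspaces of $\Delta$, acting on pairs $(A,h)$, are mutually orthogonal with respect to $\cQ$. We treat them in turn.

\subsection{The kernel and the high eigenspaces}
\begin{prop}\label{prop:high}
Suppose that $(A,h)\neq0$ satisfies $\Delta A=\lambda A$ and $\Delta h=\lambda h$, where $\lambda=0$ or $\lambda\geq8n$. Then $\cQ(A,h)>0$.
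\end{prop}
\begin{proof}
If $\lambda=0$, then $A$ and $h$ are invariant. Since $-\Id\in K$, we have $A=0$, and $h=\alpha\Id+\beta J$ with constants $\alpha,\beta$. By~\eqref{eq:2nd-var},
\[
\cQ(A,h)=2c\int_MN(N-1)\alpha^2+N\beta^2\,d\mu_g>0.
\]
If $\lambda\geq8n$, we use $\cR\geq0$, $\tr(h^2)\leq|h|^2$ and Lemma~\ref{lemm:P}(a) to get
\[
\cQ(A,h)\geq(\lambda-2\rho)\|A\|^2-4\sqrt{c\lambda}\,\|A\|\|h\|+(\lambda-2c)\|h\|^2.
\]
Now $\lambda-2\rho\geq4n-4\geq8$ and $\lambda\geq24$. By~\eqref{eq:c},
\[
(\lambda-2\rho)\Big(1-\frac{2c}\lambda\Big)\geq8\cdot\frac{13}{15}>\frac{32}5\geq4c.
\]
So the right-hand side above is positive definite in $(\|A\|,\|h\|)$.
\end{proof}

\subsection{The first eigenspace}
When $\lambda=2\rho$, the first term in~\eqref{eq:2nd-var} vanishes. The coupling term must then be absorbed by the three algebraic terms in $A$. To do this we decompose $Ph$ into three matching pieces.

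For a $3$-form $\Omega$, define $\widehat\Omega\in\Omega^1(\fso(TM))$ by $\langle\widehat\Omega_UV,W\rangle=\Omega(U,V,W)$. Then
\begin{equation}\label{eq:hat}
\langle A,\widehat\Omega\rangle=\langle\sigma A,\Omega\rangle,\qquad\sigma\widehat\Omega=3\Omega,\qquad\tau\widehat\Omega=0.
\end{equation}
For a vector field $X$, let $\Omega_X=X^\flat\wedge\omega$, where $\omega(U,V)=\langle JU,V\rangle$. Expanding the wedge product gives
\begin{equation}\label{eq:Omega}
(\widehat{\Omega}_X)_i=\langle X,e_i\rangle J+X\wedge Je_i,\qquad|\Omega_X|^2=(n-1)|X|^2.
\end{equation}

\begin{prop}\label{prop:squares}
Suppose that $\Delta A=2\rho A$ and that $h$ is given by~\eqref{eq:h}. Let $X_k=\nabla f_k$, and define $\xi\in\Omega^1(\fso(TM))$ by
\[
\xi_i=e_i\wedge X_2+Je_i\wedge X_4-\frac1\rho\langle X_3,e_i\rangle J.
\]
Then
\begin{align}\label{eq:squares}
\tfrac12\cQ(A,h)={}&\big(\cR(A+t\xi),A+t\xi\big)+\|t\,\tau A+X_1\|^2+\|t\,\sigma A+\Omega_{X_3}\|^2\\
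\nonumber&+(2n-5)\|X_1\|^2+\|2X_1-\rho X_2\|^2+\|X_3-\rho X_4\|^2.
\end{align}
\end{prop}
\begin{proof}
Since $J$ is parallel, $P(h'J)(e_i)=(Ph')(Je_i)$ for any endomorphism field $h'$. By Lemma~\ref{lemm:P}(b),
\[
(Ph)_i=X_1\wedge e_i+\cR(e_i\wedge X_2)+X_3\wedge Je_i+\cR(Je_i\wedge X_4).
\]
Using~\eqref{eq:Omega} and $\cR J=\rho J$, we rewrite this as
\[
(Ph)_i=X_1\wedge e_i+(\widehat\Omega_{X_3})_i+\cR\xi_i.
\]
By~\eqref{eq:wedge} and~\eqref{eq:hat}, it follows that
\[
\langle A,Ph\rangle=\langle\tau A,X_1\rangle+\langle\sigma A,\Omega_{X_3}\rangle+\langle\cR A,\xi\rangle.
\]
We substitute this into~\eqref{eq:2nd-var} and complete the three squares. This shows that $\frac12\cQ(A,h)$ equals the first line of~\eqref{eq:squares} plus
\begin{align}\label{eq:S}
S={}&(\rho-c)\|h_+\|^2+(\rho+c)\|h_-\|^2+c\|\tr h\|^2\\
\nonumber&-c\,(\cR\xi,\xi)-\|X_1\|^2-(n-1)\|X_3\|^2.
\end{align}
Here $h_+$ and $h_-$ are the symmetric and skew parts of $h$, and we used $\tr(h^2)=|h_+|^2-|h_-|^2$.

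It remains to compute $S$. Let $f,f'$ be first eigenfunctions with gradients $X,X'$. Then $\tr\nabla^2f=-2\rho f$, and integration by parts and the Bochner formula give
\[
(X,X')=2\rho\,(f,f'),\qquad(\nabla^2f,\nabla^2f')=\rho\,(X,X'),\qquad(X,JX')=0.
\]
The last identity holds because $JX'$ is divergence-free. Consequently
\begin{align*}
\rho\|h_+\|^2&=n\|X_1\|^2-2(X_1,\rho X_2)+\|\rho X_2\|^2,\\
\rho\|h_-\|^2&=n\|X_3\|^2-2(X_3,\rho X_4)+\|\rho X_4\|^2,\\
\rho\|\tr h\|^2&=2\|nX_1-\rho X_2\|^2.
\end{align*}
Next, \eqref{eq:FS} gives the pointwise identities
\begin{align*}
\langle\cR(e_i\wedge X),e_i\wedge X\rangle&=\langle\cR(Je_i\wedge X),Je_i\wedge X\rangle=\rho|X|^2,\\
\langle\cR(e_i\wedge X),Je_i\wedge Y\rangle&=\rho\langle JX,Y\rangle.
\end{align*}
We also have $|J|^2=n$, $\langle J,e_i\wedge X\rangle=\langle JX,e_i\rangle$ and $\langle J,Je_i\wedge X\rangle=\langle X,e_i\rangle$. The cross terms in $\langle\cR\xi,\xi\rangle$ which involve $X_2$ are therefore multiples of $\langle JX_2,X_3\rangle$ and $\langle JX_2,X_4\rangle$, and these integrate to zero. We obtain
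\[
(\cR\xi,\xi)=\rho\|X_2\|^2+\rho\|X_4\|^2+\frac n\rho\|X_3\|^2-2(X_3,X_4)=\rho\|X_2\|^2+\|h_-\|^2.
\]

The terms of~\eqref{eq:S} which involve $f_3$ and $f_4$ now add up to
\[
\rho\|h_-\|^2-(n-1)\|X_3\|^2=\|X_3-\rho X_4\|^2.
\]
For the remaining terms, put $Y=\rho X_2$ and recall that $\rho=(2n-1)c$. Multiplied by $2n-1$, they add up to
\begin{align*}
&(2n-2)\big(n\|X_1\|^2-2(X_1,Y)+\|Y\|^2\big)+2\|nX_1-Y\|^2-\|Y\|^2-(2n-1)\|X_1\|^2\\
&\qquad=(2n-1)^2\|X_1\|^2-4(2n-1)(X_1,Y)+(2n-1)\|Y\|^2\\
&\qquad=(2n-1)\big((2n-5)\|X_1\|^2+\|2X_1-Y\|^2\big).
\end{align*}
Thus $S$ is the second line of~\eqref{eq:squares}.
\end{proof}

\begin{prop}\label{prop:low}
Suppose that $(A,h)\neq0$ satisfies $\Delta A=2\rho A$ and $\Delta h=2\rho h$. Then $\cQ(A,h)>0$.
\end{prop}
\begin{proof}
Since $\cR\geq0$ and $n\geq3$, every term in~\eqref{eq:squares} is non-negative. Suppose that they all vanish. Then $X_1=X_2=0$ and $X_3=\rho X$, where $X=X_4$. By~\eqref{eq:Omega}, $\xi=-\widehat\Omega_X$. Put $A'=A+t\xi$. The first three terms of~\eqref{eq:squares}, together with~\eqref{eq:hat}, give
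\begin{equation}\label{eq:equality}
\cR A'=0,\qquad\tau A'=0,\qquad\sigma A'=-\Big(\frac\rho t+3t\Big)\Omega_X.
\end{equation}
We contract the last equation with $\omega$. Each $A'_U$ anticommutes with $J$, and so is orthogonal to $J$. Hence, for any vector $W$,
\[
\sigma A'(e_j,Je_j,W)=2\langle A'_{j}Je_j,W\rangle+2\langle A'_W,J\rangle=-2\langle J\tau A',W\rangle=0.
\]
On the other hand, $\Omega_X(e_j,Je_j,W)=(N-2)\langle X,W\rangle$. It follows that $X=0$. Thus all the $f_k$ vanish, $h=0$ and $A=A'$. Now~\eqref{eq:equality} and Lemma~\ref{lemm:first}(b) give $A=0$, a contradiction.
\end{proof}

We can now prove our main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemm:YM}, $D$ is Yang--Mills with curvature $\cR-c$. The eigenvalues of this operator are $-c$, $2-c$ and $\rho-c$, and none of them is zero by~\eqref{eq:c}. So $F$ maps $\Lambda^2TM$ isomorphically onto $\fso(TM)$. For vectors $Z,W$ of type $(0,1)$ we have $F_{Z,W}=-c\,Z\wedge W$. This proves (b).

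The holonomy algebra contains the values of $F$ and of $DF$. The former span $\fso(TM)$. Since $\nabla R=0$, formula~\eqref{eq:DF} shows that the latter span $TM\wedge e_0$. As $\CC\PP^n$ is simply connected, (a) follows.

For (c), expand a smooth variation $a\neq0$ into eigensections of $\Delta$. The components are mutually orthogonal with respect to $\cQ$. By Lemma~\ref{lemm:spectrum} and Propositions~\ref{prop:high} and~\ref{prop:low}, $\cQ$ is positive on each non-zero component. Hence $\cQ(a)>0$, and we conclude by Lemma~\ref{lemm:gauge}.
\end{proof}

\section{Nearby metrics and stable critical points of $F_\ep$}
In this section we deduce the other two theorems from the positivity of $\cQ$.

\begin{proof}[Proof of Theorem~\ref{thm:nearby}]
Fix $\alpha\in(0,1)$, and keep the Euclidean structure of $E$ fixed. For a metric $g'$ and a form $a\in\Omega^1(\fso(E))$, both of class $C^{2,\alpha}$, define
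\[
\Phi(g',a)=d_{D+a}^{*'}F_{D+a}+d_{D+a}\,d_D^*a\in C^{0,\alpha}.
\]
Here $*'$ denotes the adjoint with respect to $g'$, and $*$ the adjoint with respect to $g$. The map $\Phi$ is smooth and $\Phi(g,0)=0$. Its derivative in $a$ at $(g,0)$ is the elliptic operator associated with $\cQ$, which is invertible by Lemma~\ref{lemm:gauge}. By the implicit function theorem, for $g'$ near $g$ there is a solution $a$ of $\Phi(g',a)=0$, and $a\to0$ in $C^{2,\alpha}$ as $g'\to g$. If $g'$ is smooth, then so is $a$, by elliptic regularity.

Let $D'=D+a$ and $\varphi=d_D^*a$. With respect to $g'$ we have
\[
(d_{D'}^{*'}F_{D'},d_{D'}\varphi)=(F_{D'},[F_{D'},\varphi])=0.
\]
So the two terms of $\Phi$ are orthogonal, and both vanish. In particular $D'$ is Yang--Mills for $g'$.

As a quadratic form on $W^{1,2}$, the gauge-fixed second variation of $D'$ converges to $\cQ$ as $g'\to g$. It is therefore positive definite for $g'$ close to $g$, and $D'$ is strictly stable as in Lemma~\ref{lemm:gauge}. Finally, the injectivity of the curvature is an open condition in $a\in C^2$. So is the condition that the values of the curvature and of its first derivative span $\fso(E)$.
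\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Higgs}]
Let $u$ be the unit section of the second summand of $E\oplus\RR$, and extend $D$ by $Du=0$. The extended connection is Yang--Mills and has the same curvature. Since also $|u|\equiv1$, the pair $(u,D)$ is a critical point of $F_\ep$ for every $\ep$.

Consider a variation $(v,a)$, and write $a=a'+b\wedge u$, with $a'\in\Omega^1(\fso(E))$ and $b\in\Omega^1(E)$. The infinitesimal gauge transformations $(-\varphi u,d_D\varphi)$ lie in the null space of the second variation. After adding one of them, with $\varphi=v\wedge u$, we may assume that $v=v_0u$ for a function $v_0$. Then $Dv+au=dv_0\,u+b$. By~\eqref{eq:Q} and~\eqref{eq:brackets},
\begin{align*}
\tfrac12\delta^2F_\ep(u,D)(v,a)={}&\ep^2Q(a')+\ep^2\|d_Db\|^2-\ep^2\int_M\langle F_{ij},b_i\wedge b_j\rangle\,d\mu_g\\
&+\|b\|^2+\|dv_0\|^2+\ep^{-2}\|v_0\|^2.
\end{align*}
By Theorem~\ref{thm:main}, $Q(a')\geq0$. The curvature integral is at most $C(n)\|b\|^2$. Hence the second variation is non-negative as soon as $C(n)\ep^2\leq1$.
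\end{proof}

\end{document}
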